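\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
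\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bGamma}{\mathbf{\Gamma}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\codim}{\operatorname{codim}}

\begin{document}

\title{Arbitrary systems of forms in almost linearly many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that any $R$ forms of degree at most $d$ over a number field $K$, in more than $R(\log 3R)^{C(d)}$ variables, have a nontrivial common zero in a cyclotomic extension of $K$. Artin's conjecture that $\bbQ^{\mathrm{ab}}$ is a $C_1$ field predicts the threshold $dR$, while the known general bound is of order $R^{2^{d-1}}$. The result comes from a local-global theorem with no nonsingularity hypothesis. The zero locus of the forms always contains a geometrically integral complete intersection over $K$, of codimension at most $R(\log 3R)^{C(d)}$, whose smooth locus satisfies the Hasse principle and weak approximation. To show this we establish the Hardy--Littlewood formula for any system, possibly singular and of differing degrees, whose linear subspaces of a certain polylogarithmic dimension form a family of the expected dimension.
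\end{abstract}

\section{Introduction}

\subsection{Results}

Under suitable nonsingularity hypotheses, the circle method can treat $R$ equations in a number of variables proportional to $R$. The model for such results is the following.

\begin{theorem}[Rydin Myerson \cite{RM1}]\label{thm:RM}
Suppose that $R$ quadratic forms with integer coefficients in $n\ge 9R$ variables define a smooth complete intersection. Then their integer zeros obey the Hardy--Littlewood asymptotic formula, and the Hasse principle holds.
\end{theorem}

We ask what remains true when nothing is assumed about the forms except a bound on their degrees. One must then be prepared to pass to a subvariety. For instance, if one equation is an anisotropic quadratic form in a few of the variables, then every rational point is singular. Our main result, proved in \S\ref{sec:final}, is that a subvariety of almost linear codimension always suffices.

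Say that a variety $X$ over a number field $K$ satisfies \emph{smooth weak approximation} if $X_{\mathrm{sm}}(K)$ is dense in $\prod_v X_{\mathrm{sm}}(K_v)$. This includes the Hasse principle for the smooth locus $X_{\mathrm{sm}}$.

\begin{theorem}\label{thm:main}
For each $d$ there is a constant $C=C(d)$ with the following property. Let $F_1,\dots,F_R$ be any forms of positive degree at most $d$ over a number field $K$, in $n>R(\log 3R)^C$ variables. Then their zero locus in $\bbP^{n-1}$ contains a geometrically integral complete intersection $X$ over $K$, defined by at most $R(\log 3R)^C$ forms of degree at most $d$, such that:
\begin{enumerate}[(i)]
\item $X$ satisfies smooth weak approximation over every finite extension of $K$;
\item for each finite place $v$ of $K$, the variety $X$ has a smooth point over a finite unramified extension of $K_v$.
\end{enumerate}
\end{theorem}

The two conclusions combine to give an unconditional existence theorem.

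\begin{theorem}\label{thm:cyc}
Any $R$ forms of positive degree at most $d$ over a number field $K$, in more than $R(\log 3R)^{C(d)}$ variables, have a nontrivial common zero over $K(\zeta)$ for some root of unity $\zeta$. In particular, any such system over $\bbQ^{\mathrm{ab}}$ has a nontrivial zero over $\bbQ^{\mathrm{ab}}$.
\end{theorem}

Artin conjectured that $\bbQ^{\mathrm{ab}}$ is a $C_1$ field; see Lang \cite{Lang}. This would mean that $n>dR$ suffices, and norm forms show that one can do no better. So for fixed $d$, Theorem~\ref{thm:cyc} gives the conjectured bound up to a power of $\log 3R$. It has a consequence for linear spaces which is of interest already for a single form.

\begin{corollary}\label{cor:linear}
Let $d\ge2$ and $s\geq 1$. If $n\ge Rs^{d-1}(\log 3Rs)^{C'(d)}$, then any $R$ forms of positive degree at most $d$ in $n$ variables over $\bbQ^{\mathrm{ab}}$ vanish on an $s$-dimensional vector space defined over $\bbQ^{\mathrm{ab}}$.
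\end{corollary}

Even over $\bbC$ one needs $n\gg_d Rs^{d-1}$ for this.

The subvariety in Theorem~\ref{thm:main} is chosen to satisfy a simple geometric condition.

\begin{definition}
A \emph{system} $\cF$ is a finite list of forms, each with a specified positive degree. Write $V(\cF)$ for its affine zero locus and $\cD(\cF)$ for the sum of the degrees. Let $\cF^{[m]}$ be the system in vectors $x_1,\dots,x_m$ consisting of the coefficients of the polynomials $F(t_1x_1+\dots+t_mx_m)$ in $t_1,\dots,t_m$, for $F\in\cF$. Put
\[
\ex_m(\cF)=\#\cF^{[m]}-\codim V(\cF^{[m]})\ge 0 .
\]
We call $\cF$ \emph{$m$-regular} if $\ex_m(\cF)=0$.
\end{definition}

Thus $\cF$ is $m$-regular when the $m$-tuples spanning a subspace of $V(\cF)$ form a variety of the expected dimension. We show that this is all the circle method needs.

\begin{theorem}\label{thm:HL}
For each $d$ there is a constant $C_0=C_0(d)$ with the following property. Let $K$ be a number field of degree $D$ with ring of integers $\cO$. Let $\cF$ be an $m$-regular system of $R$ forms over $K$ in $n$ variables, with degrees between $2$ and $d$, where $m\ge(\log 3R)^{C_0}$. Let $W\ge 0$ be smooth and compactly supported on $(K\otimes\bbR)^n$, let $q$ be a positive integer and let $b\in\cO^n$. Then there are $\mathfrak c\ge0$ and $\delta>0$ such that
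\[
\sum_{\substack{x\in\cO^n\cap V(\cF)\\ x\equiv b \bmod q}}W(P^{-1/D}x)
=\mathfrak c\,P^{n-\cD(\cF)}+O(P^{n-\cD(\cF)-\delta}).
\]
Suppose that $\cF$ has a nonsingular zero in $(K\otimes\bbR)^n$ at which $W>0$, and a nonsingular zero congruent to $b$ modulo $q$ in $\cO_v^n$ for every finite place $v$. Then $\mathfrak c$ is a convergent product of local densities, and is positive.
\end{theorem}

An $m$-regular system can be very singular. The codimension of its singular locus need only be a power of $\log 3R$, as one sees by taking $R$ forms in disjoint sets of variables. At the other extreme we obtain the following.

\begin{corollary}\label{cor:smooth}
A smooth complete intersection of $R$ hypersurfaces of degrees at most $d$ in $\bbP^{n-1}$, over any number field, satisfies the Hasse principle and weak approximation if $n>R(\log 3R)^{C(d)}$.
\end{corollary}

These results have two limitations. We do not show that $X$ has smooth points over $K_v$ itself, and this is why Theorem~\ref{thm:cyc} requires an extension of $K$ even when $K$ is totally imaginary. Also, the exponents $C(d)$ are large, and we have not computed them.

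\subsection{Related work}

For nonsingular systems of equal degree, Birch \cite{Birch} needs a number of variables quadratic in $R$. Browning and Heath-Brown \cite{BHB} treat differing degrees, and Frei and Madritsch \cite{FM} extend their work to number fields. Rydin Myerson obtains linear growth for smooth systems of quadrics \cite{RM1} and cubics \cite{RM2}, and for generic systems of equal degree \cite{RM3}. Kim and Yeon \cite{KY} have lowered the constant for quadrics. Where these linear bounds apply they are stronger than Corollary~\ref{cor:smooth}.

For arbitrary systems over totally imaginary fields, the diagonalisation methods of Leep and Schmidt \cite{LS} and Wooley \cite{Wooley} give a zero in $O_d(R^{2^{d-1}})$ variables. We know of no better published bound over $\bbQ^{\mathrm{ab}}$ for general $d$. Lampert, Snowden and Ziegler \cite{LSZ} prove polynomial bounds for forms of odd degree over any number field, with an exponent depending on $d$. Dietmann and Wooley \cite{DW} show that $R$ cubic forms in more than $30R^2$ variables have a rational zero. Our bound is almost linear in every degree, at the price of a cyclotomic extension.

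The plan of passing to a subvariety and then applying the circle method is due to Schmidt \cite{Schmidt}. Lampert and Ziegler \cite{LZ} introduced rank relative to the equations of lower degree. They used it to place any $R$ forms in an ideal generated by a regular sequence of length $O_d(R^{A(d)})$; see also Lampert \cite{Lampert}. Over number fields Theorem~\ref{thm:main} reduces this length to $R^{1+o(1)}$. As in the semistability argument of \cite{DW}, we eliminate a whole space of forms at once, at a cost proportional to its dimension.

Several other ideas are borrowed. Lemma~\ref{lem:weyl} compares two exponential sums, following Bentkus and G\"otze \cite{BG} and the repulsion principle of \cite{RM1}. It does so relative to a pseudorandom weight, in the manner of Green and Tao \cite{GT}. The Taylor expansion in Lemma~\ref{lem:removal} comes from Kazhdan, Lampert and Polishchuk \cite{KLP}. The problem of removing the extra equations it creates is also met in \cite{LZ}, where it is solved differently. Baily and Lampert \cite{BL} use counts of solutions to multilinear equations to compare ranks over different fields, as we do in \S\ref{sec:descent}. Lemma~\ref{lem:pos} is a relative form of a positivity argument of Lovett \cite{Lovett}, and \eqref{eq:shrink} plays the part of Davenport's shrinking lemma. Lemma~\ref{lem:local} is modelled on Musta\c t\u a's work on jets \cite{Mustata}.

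\subsection{Notation}\label{sec:notation}

We write $\cF_e$ and $\cF_{<e}$ for the members of $\cF$ of degree $e$ and of degree less than $e$, and $(\cF)$ for the ideal generated by $\cF$. Members may be zero or linearly dependent. Linear combinations of members are understood formally, so that the combinations of $\cF_e$ form a space of dimension $\#\cF_e$. For $F$ of degree $e$, let $\Gamma_F$ be the symmetric multilinear form with $\Gamma_F(x,\dots,x)=e!\,F(x)$. Let $\cY_u(\cF)$ be the system in vectors $x_1,\dots,x_u$ consisting of the forms $\Gamma_F(x_{i_1},\dots,x_{i_e})$ with $F\in\cF$ and $i_1<\dots<i_e$.

In \S\S\ref{sec:alg}--\ref{sec:circle} all systems have degrees at most $d$ and at most $2^m$ members, where $m$ is large in terms of $d$. The exponent in $m^{O(1)}$ depends only on $d$. \emph{Sufficiently regular} means $m^c$-regular for a large enough $c=c(d)$. The exponents in the conclusion of a lemma do not change when this $c$ is increased. Our auxiliary systems have at most $2^m m^{O(1)}\le 2^{2m}$ members, and we apply earlier results to them with $2m$ in place of $m$ without further comment.

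For $x\in (K\otimes\bbR)^n$ put $|x|=\max_{\tau,i}|\tau x_i|^D$ and $\|x\|^2=\sum_{\tau,i}|\tau x_i|^2$, where $\tau$ runs over the embeddings $K\to\bbC$. So $\cO$ has $\asymp P$ elements with $|x|\le P$. We write $\mathrm N$ for the absolute norm, and $\ee(t)=e^{2\pi i t}$. Groups of characters are written additively, with $(q\chi)(y)=\chi(qy)$ for $q\in\cO$.

Constants implied by $\ll$ may depend on $K$, the system, any fixed weight function, and the parameters $T$ and $\epsilon$. They never depend on a character, on a size such as $P$ or $H$, or on the lower order terms of a polynomial.

\subsection{Structure of this paper}

Two statements are proved together by induction on $d$. Proposition~\ref{prop:red} says that a system which is not regular can be simplified cheaply. Proposition~\ref{prop:equi} says that the values of a regular system are equidistributed to moduli almost as large as the values themselves. In \S\ref{sec:alg} we develop the algebra. We prove Proposition~\ref{prop:equi} in \S\ref{sec:equi}, and deduce Proposition~\ref{prop:red} from it in \S\ref{sec:red}. We apply the circle method in \S\ref{sec:circle}, and prove the theorems in \S\ref{sec:final}.

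\section{Reductions and strength}\label{sec:alg}

In this section $k$ is any algebraic extension of $\bbQ$.

\begin{definition}
A \emph{reduction} of $\cF$ over $k$, of degree $e$ and \emph{ratio} $L$, consists of a nonzero space $U$ of $k$-linear combinations of $\cF_e$ and a system $\cN$ over $k$ of at most $L\dim U$ forms of degree less than $e$, such that $U\subset(\cF_{<e},\cN)$.
\end{definition}

Our algebraic goal is the following result, proved in \S\ref{sec:red}.

\begin{proposition}\label{prop:red}
A system over $k$ which is not $m$-regular has a reduction over $k$ of ratio $m^{O(1)}$.
\end{proposition}

When $d=1$ a system which is not $m$-regular is linearly dependent, and we can take $\cN$ empty. Proposition~\ref{prop:equi} below is vacuous for $d=1$. \emph{From now until the end of \S\ref{sec:red} we take $d\ge2$ and assume both propositions for $d-1$.}

\subsection{First properties}

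To \emph{perform} a reduction, delete $\dim U$ members of $\cF_e$ so that the rest span a complement to $U$, and append $\cN$. The ideal can only grow. A form of degree $e$ contributes $\binom{M+e-1}{e}$ members to $\cF^{[M]}$, so if $M\ge d(L+1)$ then $\#\cF^{[M]}$ falls by at least $\dim U$. It can never fall below the original value of $\codim V(\cF^{[M]})$. Hence, for $M\geq d(L+1)$,
\begin{equation}\label{eq:budget}
\text{a sequence of reductions of ratio $L$ deletes at most $\ex_M(\cF)$ forms.}
\end{equation}
In particular an $M$-regular system has no reduction of ratio $L$ over $\bar\bbQ$.

By Krull's theorem, appending one form increases $\ex_M$ by an amount between $0$ and $M^d$. Say that $\cE$ is \emph{derived from $\cF$ with $s$ vectors} if it consists, for each $F\in\cF$, of some linearly independent combinations of the coefficients of $F(t_1x_1+\dots+t_sx_s)$. An example is $\cY_s(\cF)$. In this case $\cE^{[M]}$ is derived from $\cF$ with $sM$ vectors. So $\cE$ is $M$-regular whenever $\cF$ is $sM$-regular.

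Suppose that $\cF$ is $(s+1)$-regular. Then the forms $F(x)$ and $\nabla F(x)\cdot y_i$ for $1\le i\le s$ define a complete intersection, and so
\begin{equation}\label{eq:corank}
\text{the Jacobian of $\cF$ has corank $j$ only in codimension $\ge sj$ on $V(\cF)$.}
\end{equation}
In particular, let $\cF$ be $2$-regular and let $Z\subset V(\cF)$ be irreducible of codimension $\rho$. At a general point of $Z$ the corank is at most $\rho$. Therefore
\begin{equation}\label{eq:localeq}
\text{$\cF$ and $2\rho$ further polynomials generate the ideal of $Z$ near a general point.}
\end{equation}

\begin{definition}
For $f$ of degree $e\ge2$, let $\str(f\mid\cG)$ be the least size of a system $\cN$ over $\bar\bbQ$, of degrees less than $e$, with $f\in(\cG,\cN)$. A \emph{weighting} of a system $\cF$ with degrees at least $2$ is a choice of numbers $r_F\ge1$ such that
\[
\str\Big(\sum_{F\in\cF_e}a_FF\;\Big|\;\cF_{<e}\Big)\ge\min\{r_F:a_F\ne0\}
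\]
for all $e$ and all nonzero $(a_F)$ over $\bar\bbQ$. We put $\sigma=\sum_F 1/r_F$. We call $\cF$ \emph{sufficiently strong} if it has a weighting with every $r_F\le 2^m$ and $\sigma\le m^{-c}$, for a large enough $c=c(d)$. The convention of \S\ref{sec:notation} on increasing $c$ applies here too.
\end{definition}

\begin{lemma}\label{lem:weights}
Let $\cF$ be a system over $k$ with degrees at least $2$.
\begin{enumerate}[(i)]
\item Suppose that $\cF$ has no reduction of ratio $L\ge 2$ over $\bar\bbQ$. After an invertible $k$-linear change of each list $\cF_e$, it has a weighting with $r_F\le L\,\#\cF$ and $\sigma\le 2d(m+1)/L$.
\item A weighted system has no reduction of ratio less than $1/\sigma$.
\item If $\cF$ is weighted, then a system derived from it with $s$ vectors is weighted by giving the weight $r_F$ to each form derived from $F$. This multiplies $\sigma$ by at most $s^d$.
\end{enumerate}
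\end{lemma}

\begin{proof}
(i) Let $E_t$ be the constructible cone of combinations $f$ of $\cF_e$ which can be written
\[
f=\sum_{G\in\cF_{<e}}c_GG+\sum_{i\le t}u_iv_i,\qquad 0<\deg u_i<e .
\]
By generic smoothness, there is a solution $(f,c,u,v)$ of this equation at which the first order deformations give a space of $\dot f$ of dimension at least $\dim E_t$. Differentiating the equation shows that every such $\dot f$ lies in $(\cF_{<e},u_i,v_i)$. So either $\dim E_t=0$ or $L\dim E_t<2t$. A general subspace of codimension $j-1$ therefore meets $E_{Lj/2}$ only at the origin. Choose a basis adapted to a general flag over $k$, and give its $j$th member the weight $Lj/2$.

(ii) A space $U$ of dimension $u$ contains a nonzero combination omitting the $u-1$ members of least weight. Every other member has weight at least $u/\sigma$, so $\#\cN\ge u/\sigma$.

(iii) Substitute $x_i=t_ix$. A combination of the derived forms of degree $e$ becomes $\sum a_F(t)F(x)$, where the polynomial $a_F$ is nonzero for exactly those $F$ which are involved. The derived forms of lower degree become multiples of members of $\cF_{<e}$. Now take $t$ general.
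\end{proof}

By (ii) and the inductive hypothesis, a sufficiently strong system with degrees less than $d$ is sufficiently regular. By (i) and \eqref{eq:budget}, the converse holds in all degrees up to $d$, after a change of basis.

\subsection{From local equations to global ones}

The next lemma lets us pass to a limit in an ideal membership, at a cost governed by the excess of the limiting system.

\begin{lemma}\label{lem:limit}
There is $M=m^{O(1)}$ with the following property. Let $\cH(\lambda)$ be a system with degrees less than $d$ and coefficients in $k[\lambda]$, such that $\ex_M(\cH(0))\le t\le 2^m$. Then there is a system $\cN$ over $k$ of at most $m^{O(1)}t$ forms of degree less than $d$ such that, for all forms $f$ over $k$,
\[
\lambda^df\in(\cH(\lambda))\quad\Longrightarrow\quad f\in(\cH(0),\cN).
\]
\end{lemma}

\begin{proof}
Let $L$ be the ratio given by Proposition~\ref{prop:red} in degree $d-1$, and let $M=\lceil d(L+1)\rceil$. Perform reductions on $\cH(0)$ until it is $m$-regular. By \eqref{eq:budget} we obtain a regular sequence $\cS(0)\cup\cN_1$ whose ideal contains $\cH(0)$, where $\#\cN_1\le Lt$ and $\cS(\lambda)$ consists of all but at most $t$ members of $\cH(\lambda)$.

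Put $J=(\cS(\lambda),\cN_1)$. Every relation among these generators modulo $\lambda$ is a Koszul relation, and so it lifts to $k[\lambda]$. It follows that $\lambda$ is not a zero divisor modulo $J$.

Each omitted member of $\cH(\lambda)$ is congruent modulo $J$ to $\lambda H'(\lambda)$, for some form $H'$ of the same degree. Let $\cH_1(\lambda)$ consist of $\cS(\lambda)$, $\cN_1$ and these forms $H'$. If $\lambda\phi\in(\cH(\lambda))$, then $\lambda(\phi-\sum c_{H'}H')\in J$ for suitable $c_{H'}$, and hence $\phi\in(\cH_1(\lambda))$.

The system $\cH_1$ is obtained from a subsystem of $\cH$ by appending at most $(L+1)t$ forms. Thus $\ex_M(\cH_1(0))\le m^{O(1)}t$, and we may repeat the construction. After $d$ steps we have $f\in(\cH_d(\lambda))$, and we set $\lambda=0$.
\end{proof}

\begin{lemma}\label{lem:removal}
Let $\cG$ be a sufficiently regular system over $k$ with degrees less than $d$. Let $U$ be a space of combinations of forms of degree $d$ over $k$, and let $1\le t\le 2^m$. Let $Z$ be a set of $k$-points whose Zariski closure has codimension at most $t$ in $V(\cG)$. Suppose that for each $z\in Z$ there are $u_1,\dots,u_t$ in the maximal ideal $\mathfrak m_z$ of the local ring at $z$, and a subspace $U_z\subset U$ of codimension at most $j$, such that
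\[
U_z\subset(\cG)+\mathfrak m_z\cdot(u_1,\dots,u_t)
\]
in that local ring. Then a subspace of $U$ of codimension at most $(d+1)j$ lies in $(\cG,\cN)$, where $\cN$ is a system over $k$ of at most $m^{O(1)}t$ forms of degree less than $d$.
\end{lemma}

\begin{proof}
Let $\cG_z$ consist of the homogeneous parts of $G(z+y)$ of degrees $1,\dots,\deg G-1$ in $y$, for $G\in\cG$. Let $\cN_z$ consist of the parts of degrees $1,\dots,d-1$ of the power series $u_i(z+y)$. The part of $f(z+y)$ of degree $d$ is $f(y)$, so the hypothesis gives
\[
U_z\subset(\cG,\cG_z,\cN_z).
\]
We have to remove $\cG_z$, which may have far more than $t$ members.

We may assume that $Z$ has irreducible closure. Choose $z_0,\dots,z_d\in Z$. Let $\cH(\lambda)$ be the system in two vectors $x,y$ consisting of
\[
\cG^{[2]}(x,y),\qquad \cG_{z_i}(x+i\lambda y),\qquad \cN_{z_i}(x+i\lambda y)\qquad(0\le i\le d).
\]
If $f\in\bigcap_iU_{z_i}$, then
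\[
d!\,\lambda^df(y)=\sum_{i=0}^d(-1)^{d-i}\binom di f(x+i\lambda y)\in(\cH(\lambda)).
\]

Let $M$ be as in Lemma~\ref{lem:limit}, and let $\cH^*$ be $\cH(0)$ with the $\cN_{z_i}$ left out. Regard the $z_i$ as variables for a moment. Then $\cH^{*[M]}$ together with the forms $G(z_i)$ is derived from $\cG$ with $2M+d+1$ vectors, and so it defines a complete intersection. The closure of $Z^{d+1}$ has codimension at most $(d+1)t$ in $V(\cG)^{d+1}$. By the theorem on fibre dimensions, $\ex_M(\cH^*)\le(d+1)t$ for a general choice of $z_0,\dots,z_d\in Z$.

For such a choice $\ex_M(\cH(0))\le m^{O(1)}t$. Lemma~\ref{lem:limit} gives $f(y)\in(\cH(0),\cN)$ with $\#\cN\le m^{O(1)}t$ and $\cN$ independent of $f$. Finally set $x=0$. Every member of $\cH(0)$ then vanishes, except for the forms $G(y)$.
\end{proof}

For a form $f$ of degree $d$, let $A_f$ be the constructible set of points $y=(x_1,\dots,x_{d-1})$ of $V(\cY_{d-1}(\cG))$ with the following property. The linear form $\Gamma_f(y,x_d)$ in $x_d$ lies in the span of the linear forms $\gamma(y,x_d)$, where $\gamma$ runs over the members of $\cY_d(\cG)$ involving $x_d$.

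\begin{lemma}\label{lem:geom}
Let $\cG$ be sufficiently regular with degrees less than $d$. If $A_f$ has codimension $\rho$ in $V(\cY_{d-1}(\cG))$, then $\min\{\str(f\mid\cG),2^m\}\le m^{O(1)}(\rho+1)$.
\end{lemma}

\begin{proof}
We may assume that $3\rho+1\le2^m$. Work over $\bar\bbQ$. Choose a smooth irreducible locally closed $A'\subset A_f$ of codimension $\rho$, on which the linear forms $\gamma(y,\cdot)$ have constant rank. After shrinking $A'$, we can express $\Gamma_f(y,\cdot)$ on $A'$ as a combination of them with regular coefficients. By \eqref{eq:localeq} we then have an identity
\[
\Gamma_f(y,x_d)\equiv\sum_{i\le2\rho}u_i(y)\,v_i(y,x_d)\pmod{\cY_d(\cG)}
\]
for $y$ near a general point of $A'$. Here the $u_i$ vanish on $A'$, and the $v_i$ are regular in $y$ and linear in $x_d$. The points $(y,x_d)\in V(\cY_d(\cG))$ with $y$ general in $A'$ and all $v_i=0$ form a set $Z$ of codimension at most $3\rho$. Apply Lemma~\ref{lem:removal} to $\Gamma_f$ and $\cY_d(\cG)$, with $t=3\rho+1$ and $j=0$. Then restrict to the diagonal $x_1=\dots=x_d$.
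\end{proof}

\section{Equidistribution to large moduli}\label{sec:equi}

In this section $\cF$ is a sufficiently strong system in $n$ variables with coefficients in $\cO$. We replace its equations by congruences. The moduli are nearly as large as the values of the forms, but they have no small prime factors, so no singular series appears.

A \emph{prime of size $H$} is a prime element $\varpi\in\cO$ with $H\ll\mathrm N\varpi\le|\varpi|\le H$. For large $H$ there are many of these, by the prime ideal theorem for the principal class and the unit theorem. Given a large $P$, put $P_k=P^{2^{-k}}$ and choose pairwise coprime primes $\varpi_{k,i}$ of size $P_k$, for $k\ge1$ and $1\le i\le d$. For fixed $T>0$ put
\begin{equation}\label{eq:moduli}
M_F=M_F(P,T)=\prod_{\substack{k\ge1\\ 2^kT\le r_F}}\ \prod_{i\le\deg F}\varpi_{k,i}.
\end{equation}
Only boundedly many $k$ occur. If $F$ has degree $e$, then
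\begin{equation}\label{eq:modsize}
P^{e-2dT/r_F}\ll \mathrm NM_F\asymp|M_F|\le P^e .
\end{equation}
Write $\Lambda_M(y)=\mathrm NM\cdot\one[M\mid y]$. We prove the following result in \S\ref{sec:equiproof}.

\begin{proposition}\label{prop:equi}
There is $\kappa=m^{-O(1)}$ with the following property. For each $F\in\cF$ let $f_F$ be a polynomial over $\cO$ with leading form $F$. Then for every Schwartz function $w$, every $T>0$ and every character $\xi$ of $\cO^n$ we have
\[
P^{-n}\sum_{x\in\cO^n}w(P^{-1/D}x)\,\xi(x)\Big(\prod_{F\in\cF}\Lambda_{M_F}(f_F(x))-1\Big)\ll P^{-\kappa T}.
\]
\end{proposition}

Taking $T$ small, we see that the proposition implies
\begin{equation}\label{eq:upper}
\#\{x\in\cO^n:|x|\le P,\ F(x)=v_F\text{ for all }F\in\cF\}\ll P^{n-\cD(\cF)+\epsilon},
\end{equation}
uniformly in the values $v_F$.

Put $\cG=\cF_{<d}$ and $\cY_u=\cY_u(\cG)$. By induction and Lemma~\ref{lem:weights}(iii), the proposition and \eqref{eq:upper} hold for every system derived from $\cG$ with at most $8m^2$ vectors, with some exponent $\kappa_0=m^{-O(1)}$. Let $\bF$ be the vector of members of $\cF_d$, and let $\bGamma$ be the corresponding vector of multilinear forms. Here and in \S\ref{sec:circle} we write $R=\#\cF_d$, and $\chi$ denotes a character of $\cO^R$. Let $\cX_T$ be the group of $\chi$ which are trivial on $\prod_{F\in\cF_d} M_F\cO$. Then
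\begin{equation}\label{eq:XT}
P^{dR-2d\sigma T}\ll\#\cX_T\le P^{dR}.
\end{equation}

\subsection{Multilinear sums}

A \emph{random vector of size $B$} is an element of $\cO^n$ chosen with probability proportional to $g_B(x)=\exp(-\pi B^{-2/D}\|x\|^2)$. By Poisson summation, every character of such a vector has nonnegative expectation. The event $|x|>B^{1+\epsilon}$ is negligible, and we discard it in upper bounds without comment.

Let $x_1,\dots,x_d$ be independent random vectors of sizes $H_1,\dots,H_d$. For $\gamma\in\cY_d$, let $H_\gamma$ be the product of the sizes of the vectors in $\gamma$. Put
\[
\nu_u=\prod_{\gamma\in\cY_u}H_\gamma\one[\gamma=0],\qquad
\beta(\chi)=\bbE\,\nu_d\,\chi(\bGamma(x_1,\dots,x_d)).
\]
We write $\beta_P(\chi)$ when all the sizes equal $P$.

\begin{lemma}\label{lem:pos}
Let $\gamma$ run over finitely many maps to discrete abelian groups, each multi-additive in some nonempty set of the vectors $x_i$. Let $\theta$ be a product of multi-additive maps to the unit circle, each involving a proper subset of the vectors. Then for any values $v_\gamma$,
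\[
\Big|\bbE\,\theta\,\chi(\bGamma)\prod_\gamma\one[\gamma=v_\gamma]\Big|\le\bbE\,\chi(\bGamma)\prod_\gamma\one[\gamma=0].
\]
\end{lemma}

\begin{proof}
Write each condition involving $x_i$ as an average over characters. The expectation over $x_i$ is then that of a character, so it is nonnegative. By the triangle inequality we may replace $v_\gamma$ by $0$ in these conditions, and delete the factors of $\theta$ which do not involve $x_i$. Do this for $i=1,\dots,d$ in turn.
\end{proof}

\begin{lemma}\label{lem:boxes}
Take at most $2m^2$ vectors $x_i$, with sizes $H_i\in\{H^{1/2},H,H^2\}$. Let $\gamma$ run over any subset of the forms $\Gamma_G(x_{i_1},\dots,x_{i_e})$ with $G\in\cG$ and $i_1<\dots<i_e$. The number of their common zeros over $\cO$ with $|x_i|\le H_iH^\epsilon$ is
\[
\ll H^{O(\epsilon)}\prod_iH_i^n\prod_\gamma H_\gamma^{-1}.
\]
\end{lemma}

\begin{proof}
Put $B=H^{1/2}$ and $H_i=B^{a_i}$, and choose an integer $b\asymp B^{1/D}$. Write $x_i=\sum_{l<a_i}b^lx_{il}$ with $|x_{il}|\ll BH^\epsilon$. For $\gamma$ of degree $e$, the equation $\gamma=0$ becomes
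\[
\sum_{l_1,\dots,l_e}b^{l_1+\dots+l_e}v_{l_1,\dots,l_e}=0,\qquad v_{l_1,\dots,l_e}=\Gamma_G(x_{i_1l_1},\dots,x_{i_el_e}).
\]
The exponents of $b$ take every value from $0$ to $a=\sum_j(a_{i_j}-1)$. Single out one term with each exponent, and fix the others. In turn, the first $a$ of these terms are determined modulo $b$, and the last is determined completely. So the equation holds for a proportion $\ll B^{-a-e}=H_\gamma^{-1}$ of the possible arrays $v$. Now apply \eqref{eq:upper} to the derived system in the $x_{il}$, for each choice of the arrays.
\end{proof}

We shall often single out one vector $x_i$ and fix a set $y$ of the others. Suppose that $R'$ members of $\cY_d$ involve $x_i$ and otherwise only vectors from $y$. Let $\cL\subset\cO^n$ be the module of $x_i$ at which they vanish. Its rank is $n-R'+j$ for some $j=j(y)\ge0$. Let $\Delta$ be the product of $H_\gamma/H_i$ over these members, and put
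\[
\Theta(B)=\Delta B^{R'-n}\,\#\{x\in\cL:|x|\le B\}.
\]
Let $\nu'$ be the product of $H_\gamma\one[\gamma=0]$ over the members involving only $y$. Suppose that $B$ and all the sizes lie in $\{H^{1/2},H,H^2\}$. Lemma~\ref{lem:boxes}, with $s$ copies of $x_i$, gives
\begin{equation}\label{eq:moments}
\bbE\,\nu'\,\Theta(BH^\epsilon)^s\ll H^{O(\epsilon)}\qquad(s\le m^2).
\end{equation}

There is also a pointwise lower bound. Let $B'\ge B$, and suppose that the vectors of $\cL$ with $|x|\le B'$ span a submodule of corank $l$. By Hadamard's inequality $\cL$ has covolume $\ll\Delta H^\epsilon$. As a $\bbZ$-lattice it has at least $Dl$ successive minima which are $\gg B'^{1/D}$. So Minkowski's second theorem gives
\begin{equation}\label{eq:mink}
\Theta(B)\gg H^{-\epsilon}B^j(B'/B)^l .
\end{equation}

Finally, for a character $\xi$ put $\Phi_B(\xi)=\Delta B^{R'}\,\bbE\,\one[x\in\cL]\,\xi(x)$, where $x$ has size $B$. By Poisson summation,
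\begin{equation}\label{eq:poisson}
\Phi_B(\xi)\asymp \frac{\Delta B^j}{\operatorname{covol}\cL}\sum_{\eta}\exp(-\pi B^{2/D}\|\eta\|^2),
\end{equation}
where $\eta$ runs over the coset of the dual lattice which represents $\xi$. For $0\ne q\in\cO$, the adjoint of multiplication by $q$ has norm at most $|q|^{1/D}$. It maps this coset injectively into the coset for $q\xi$. Hence
\begin{equation}\label{eq:shrink}
0\le\Phi_B(\xi)\ll(B/B')^j\,\Phi_{B'}(q\xi)\qquad\text{if }0<|q|\le B/B' .
\end{equation}
We also have $\Phi_B(\xi)\ll\Theta(B)$.

\begin{lemma}\label{lem:SZ}
Let $u\le d$, let $x_1,\dots,x_u$ have size $H$, and let $\varpi$ be a prime of size $H$. Let $A\subset\bbA^{un}$ be a constructible set over the algebraic closure of $\cO/\varpi$, described by boundedly many polynomials of bounded degree. If $\dim A\le un-\#\cY_u-\rho$ with $\rho\geq 0$, then
\[
\bbE\,\nu_u\,\one[(x_1,\dots,x_u)\bmod\varpi\in A]\ll H^{-\rho/(8d)+\epsilon}.
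\]
\end{lemma}

\begin{proof}
Partition $A$ into boundedly many pieces according to the fibre dimensions of its successive coordinate projections. For each piece there is an index $i$ with the following property. Given $y=(x_1,\dots,x_{i-1})$, the reduction of $x_i$ lies in a set $A_y$ of bounded complexity and dimension at most $n-R'-\rho/d$. By Cauchy's inequality, and Lemma~\ref{lem:boxes} with two copies of $x_{i+1},\dots,x_u$, it suffices to show that
\begin{equation}\label{eq:SZ}
\bbE\,\nu_i\,\one[x_i\bmod\varpi\in A_y]\ll H^{-\rho/(4d)+\epsilon}.
\end{equation}

Suppose that the vectors of $\cL$ with $|x|\le H^{3/4}$ span a submodule of corank $l$. Its saturation is a direct summand of $\cO^n$, and has a $\bbZ$-basis with $|x|\ll H^{3/4}$. From this basis choose vectors $z_1,\dots,z_a$, with $a\ge n-R'-l$, which are independent modulo $\varpi$. The elements $c\in\cO$ with $|c|\le H^{1/4}$ are distinct modulo $\varpi$. By the Schwartz--Zippel bound, for any $x$ the proportion of the points $x+\sum c_bz_b$ with $|c_b|\le H^{1/4}$ which reduce into $A_y$ is
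\[
\ll H^{(\dim A_y-a)/4}\le H^{(l-\rho/d)/4}\ll H^{-\rho/(4d)+\epsilon}\,\Theta(H^{1/2}).
\]
In the last step we used \eqref{eq:mink}. Summing over $x\in\cL$ with $|x|\ll H^{1+\epsilon}$, we see that the left side of \eqref{eq:SZ} is
\[
\ll H^{-\rho/(4d)+O(\epsilon)}\,\bbE\,\nu'\,\Theta(H^{1/2})\,\Theta(H^{1+2\epsilon}).
\]
Now apply Cauchy's inequality and \eqref{eq:moments}.
\end{proof}

\subsection{Cancellation at nonzero characters}

We show that $\beta_P(\chi)$ is small for every nonzero $\chi\in\cX_T$. First we treat a character belonging to a single prime, whose size matches that of the vectors.

\begin{lemma}\label{lem:oneprime}
There is $\kappa_1=m^{-O(1)}$, with $\kappa_1\le1$, such that the following holds. Let the sizes be $H,\dots,H,H^2$, and let $\varpi$ be a prime of size $H$. Suppose that $\chi\ne0$ and $\varpi\chi=0$. Let $r$ be the least weight $r_F$ among the coordinates at which $\chi$ is nontrivial. Then $\beta(\chi)\ll H^{-2\kappa_1r}$.
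\end{lemma}

\begin{proof}
Write $\chi(v)=\psi(a\cdot v)$, where $\psi$ is a nontrivial character of $\cO/\varpi$. Let $A$ be the set $A_{a\cdot\bF}$ of Lemma~\ref{lem:geom}, formed modulo $\varpi$. We have $1/\sigma\le r\le2^m$. So in characteristic zero that lemma shows that
\[
\dim A_{a\cdot\bF}\le(d-1)n-\#\cY_{d-1}-m^{-O(1)}r
\]
for every nonzero $a$ supported on the members of weight at least $r$. This is a first order statement, so it also holds modulo all but finitely many primes. Writing $y=(x_1,\dots,x_{d-1})$, we deduce from Lemma~\ref{lem:SZ} that
\begin{equation}\label{eq:Asmall}
\bbE\,\nu_{d-1}\one[y\in A]\ll H^{-m^{-O(1)}r}.
\end{equation}

For $\gamma$ derived from $G$, put $M_\gamma=M_G(H,r)$. In the following products $\gamma$ runs over the members of $\cY_d$ involving $x_d$. Define functions of $y$ by
\begin{align*}
\Omega&=\bbE_{x_d}\,\chi(\bGamma)\prod\Lambda_{\varpi M_\gamma}(\gamma),&
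\Omega_0&=\bbE_{x_d}\prod\Lambda_{\varpi M_\gamma}(\gamma),&
\Psi&=\bbE'_{x_d}\prod\Lambda_{M_\gamma}(\gamma),
\end{align*}
where $x_d$ has size $H^2$ in $\bbE_{x_d}$ and size $H$ in $\bbE'_{x_d}$. We can write $\one[\gamma=0]$ as $\one[\varpi M_\gamma\mid\gamma]$ times an average of characters of $\gamma$. These characters can be deleted by Lemma~\ref{lem:pos}. So by \eqref{eq:modsize}, with $\eta=2^{d+1}d\sigma$, we have
\begin{equation}\label{eq:tomodel}
\beta(\chi)\ll H^{\eta r}\,\bbE\,\nu_{d-1}\Omega .
\end{equation}

Let $\xi=\chi(\bGamma(y,\cdot))$. Expanding the congruences gives
\[
\Omega=\sum_{\lambda}\bbE_{x_d}(\xi+\lambda\circ\gamma)(x_d),\qquad
\Psi=\sum_{\lambda'}\bbE'_{x_d}(\lambda'\circ\gamma)(x_d).
\]
Here $\lambda$ and $\lambda'$ run over characters modulo $(\varpi M_\gamma)_\gamma$ and $(M_\gamma)_\gamma$ respectively, and all terms are nonnegative. Group the $\lambda$ according to $\lambda'=\varpi\lambda$. The character $\zeta=\xi+\lambda\circ\gamma$ satisfies $\varpi\zeta=\lambda'\circ\gamma$. It arises from at most $\Omega_0$ values of $\lambda$, because each $\lambda$ with $\lambda\circ\gamma=0$ contributes $1$ to $\Omega_0$. As in the proof of \eqref{eq:shrink}, Poisson summation gives
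\[
\sum_{\varpi\zeta=\zeta'}\bbE_{x_d}\zeta(x_d)\ll\bbE'_{x_d}\zeta'(x_d).
\]
So the terms with $\lambda'\ne0$ contribute $\ll\Omega_0(\Psi-1)$. Now suppose that $\lambda'=0$, that $\nu_{d-1}(y)\ne0$ and that $y\notin A$. Then $\zeta$ is a nonzero character modulo $\varpi$, and its expectation at size $H^2$ is negligible. We also have $\Omega\le\Omega_0$. Hence, up to a negligible error,
\[
\nu_{d-1}\Omega\ll\nu_{d-1}\Omega_0\min\{1,\ \one[y\in A]+\Psi-1\}.
\]

Splitting $\Omega_0$ according to the values of the $\gamma$ shows that $\Omega_0\ll H^\epsilon\Theta(H^2)$. So $\bbE\,\nu_{d-1}\Omega_0^2\ll H^\epsilon$, by \eqref{eq:moments}. Next, Proposition~\ref{prop:equi} for $\cY_d$ and for $\cY_{d-1}$ gives
\[
\bbE\,\nu_{d-1}(\Psi-1)\ll H^{\eta r}\,\bbE\,(\Psi-1)\prod_{\gamma\in\cY_{d-1}}\Lambda_{M_\gamma}(\gamma)\ll H^{(\eta-\kappa_0)r}.
\]
The lemma follows from Cauchy's inequality, \eqref{eq:Asmall} and \eqref{eq:tomodel}, since $\eta$ is smaller than any given negative power of $m$ when $\cF$ is sufficiently strong.
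\end{proof}

\begin{lemma}\label{lem:decay}
If $\chi\in\cX_T$ and $\chi\ne0$, then $\beta_P(\chi)\ll P^{-\kappa_1T}$.
\end{lemma}

\begin{proof}
We shrink the vectors one at a time, removing one prime from the denominator of $\chi$ at each step.

Suppose that all sizes lie in $\{H,H^2\}$, that $x_i$ has size $H^2$, and that $0<|q|\le H$. Let $\beta'$ be the average in which the size of $x_i$ is lowered to $H$, and let $u>0$. Fix the other vectors $y$. If $j(y)\le u$ we use \eqref{eq:shrink}. If $j(y)>u$, then $\Theta(H^2)\gg H^{2u-\epsilon}$ by \eqref{eq:mink}, and we use \eqref{eq:moments} with $s=m^2$. This gives
\begin{equation}\label{eq:step}
\beta(\chi)\ll H^{\lfloor u\rfloor}\beta'(q\chi)+H^{-m^2u}.
\end{equation}

Let $J$ be the largest $k$ such that $\chi$ has a nonzero component at some $\varpi_{k,i}$, and call that prime $\varpi$. For each $k<J$, apply \eqref{eq:step} with $H=P_k$ to each of the $d$ vectors, using the multipliers $\varpi_{k,1},\dots,\varpi_{k,d}$. Then apply it with $H=P_J$ to $x_1,\dots,x_{d-1}$, using the $\varpi_{J,i}$ other than $\varpi$. We arrive at the situation of Lemma~\ref{lem:oneprime}, with $H=P_J$ and $r\ge2^JT$. Writing $t=\kappa_1T$, the final average is $\ll P^{-2t}$.

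At level $k$ we take $u=2^{k+2}t/m^2$. The error term in \eqref{eq:step} is then $P^{-4t}$. The factor $H^{\lfloor u\rfloor}$ is at most $P^{4t/m^2}$, and it equals $1$ unless $2^k\ge1/T$. Since $2^k\le2^m/T$, there are at most $m+1$ levels at which it exceeds $1$. The product of all these factors is therefore at most $P^{4d(m+1)t/m^2}\le P^t$. Hence $\beta_P(\chi)\ll P^{-t}$.
\end{proof}

\subsection{Weyl differencing}

Fix a smooth, compactly supported $w\ge0$ which equals $1$ on a large ball, and fix the polynomials $f_G$ for $G\in\cG$. Put
\[
S_T(\chi)=\sup_\phi\Big|P^{-n}\sum_{x\in\cO^n}w(P^{-1/D}x)\,\chi(\bF(x))\,\ee(\phi(x))\prod_{G\in\cG}\Lambda_{M_G(P,T)}(f_G(x))\Big|,
\]
where $\phi$ runs over the real polynomials of degree less than $d$ on $\cO^n\cong\bbZ^{nD}$. By induction $S_T(0)\gg1$.

\begin{lemma}\label{lem:weyl}
For all characters $\chi,\chi'$ we have
\[
\big(S_T(\chi)S_T(\chi')\big)^{2^d}\ll\beta_P(\chi-\chi')+P^{-\kappa_0T/2}.
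\]
\end{lemma}

\begin{proof}
Let $\partial_I$ denote differencing in $x$ along the vectors $h_i$ with $i\in I$. For $0\le i\le d$ put
\[
\mu_i=\prod_G\prod_{\substack{I\subset\{0,\dots,i\}\\ \#I=\deg G}}\Lambda_{M_G}(\partial_If_G),\qquad
\lambda_i=\prod_G\prod_{\substack{I\subset\{0,\dots,i\}\\ \#I<\deg G}}\Lambda_{M_G}(\partial_If_G(x)).
\]
The weight $\mu_i$ does not depend on $x$. Let $w_i$ be the product of $w(P^{-1/D}\,\cdot\,)$ over the vertices of the cube with base $x$ and sides $h_0,\dots,h_i$.

Multiply a sum occurring in $S_T(\chi)$, taken over $x$, by the conjugate of a sum occurring in $S_T(\chi')$, taken over $x+h_0$. Let $\ee(\theta(x,h_0))$ be the resulting phase, and put
\[
\Sigma_i=P^{-n(i+2)}\sum_{x,h_0,\dots,h_i}\mu_i\,\lambda_i\,w_i\,\ee(\partial_{\{1,\dots,i\}}\theta).
\]
Since $\Lambda_M(a)\Lambda_M(b)=\Lambda_M(a)\Lambda_M(b-a)$, the product of the two sums is $\Sigma_0$. By induction $\mu_i$ has bounded mean over $|h_0|,\dots,|h_i|\ll P$. So Cauchy's inequality with the weight $\mu_i$ gives $|\Sigma_i|^2\ll\Sigma_{i+1}$. The phase in $\Sigma_d$ is $(\chi-\chi')(\bGamma(h))$, where $h=(h_1,\dots,h_d)$.

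Write $\mu_d\lambda_d=\mu(h)\rho(x,h_0,h)$, where $\mu=\prod_{\gamma\in\cY_d}\Lambda_{M_\gamma}(\gamma(h))$ and $M_\gamma=M_G$ for $\gamma$ derived from $G$. If we replace $\rho$ by $1$, then the square of the error is
\[
\ll P^{-n(d+4)}\sum_h\mu(h)\Big|\sum_{x,h_0}(\rho-1)w_d\Big|^2 .
\]
Expand the square, using a second pair $x',h_0'$. Each of the four terms counts solutions to congruences in $d+4$ vectors. For each $G$, the leading forms of these congruences involve disjoint sets of coefficients of $G$ evaluated on the span of the vectors. So they form a derived system. By induction the four terms have the same main term, with error $O(P^{-\kappa_0T})$. The main terms cancel, and so replacing $\rho$ by $1$ costs $O(P^{-\kappa_0T/2})$.

Now fix $x,h_0$, and split the sum over $h$ according to the values of the $\gamma(h)$. A form $\gamma$ of degree $e$ takes $\ll P^e/\mathrm NM_\gamma$ values divisible by $M_\gamma$. By Fourier inversion, $w_d/\prod_{i\ge1}g_P(h_i)$ is a combination of characters of $h$ with bounded total mass. So Lemma~\ref{lem:pos} bounds the total by $O(\beta_P(\chi-\chi'))$.
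\end{proof}

Put $\kappa_2=2^{-d-2}\min\{\kappa_0,\kappa_1\}$. We may assume that $16d\sigma\le\kappa_2$. Lemmas~\ref{lem:decay} and~\ref{lem:weyl} give the repulsion estimate
\begin{equation}\label{eq:repel}
S_T(\chi)S_T(\chi')\ll P^{-2\kappa_2T}\qquad\text{whenever }0\ne\chi-\chi'\in\cX_T .
\end{equation}

\subsection{The proof of Proposition~\ref{prop:equi}}\label{sec:equiproof}

\begin{proof}[Proof of Proposition~\ref{prop:equi}]
The assertion is uniform in $\xi$ and in the lower order terms. So by a partition of unity, translation and Fourier inversion, it suffices to treat the weight $w$ fixed above. Expand the congruences of degree $d$ in characters. The trivial character is dealt with by induction, and it remains to bound $\sum S_T(\chi)$ over the nonzero $\chi\in\cX_T$.

Taking $\chi'=0$ in \eqref{eq:repel} shows that each term is $\ll P^{-\kappa_2T}$. Now let $T'\ge T$. Expanding the congruences modulo $M_G(P,T)/M_G(P,T')$ in characters gives
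\[
S_T(\chi)\ll P^{2d\sigma T'}S_{T'}(\chi).
\]
So by \eqref{eq:repel}, for large $P$ each coset of $\cX_{T'}$ contains at most one $\chi$ with $S_T(\chi)>P^{-\kappa_2T'/2}$. By \eqref{eq:XT} there are $\ll P^{2d\sigma T'}$ cosets in $\cX_T$. Hence the terms with
\[
P^{-\kappa_2T'}<S_T(\chi)\le P^{-\kappa_2T'/2}
\]
contribute $\ll P^{4d\sigma T'-\kappa_2T'/2}\le P^{-\kappa_2T'/4}$. Take $T'=T,2T,4T,\dots$ until $\cX_{T'}$ is trivial. At that point $\#\cX_T\ll P^{2d\sigma T'}$, so the remaining terms satisfy the same bound. This proves the proposition with $\kappa=\kappa_2/4$.
\end{proof}

\section{The proof of Proposition~\ref{prop:red}}\label{sec:red}

Let $\cF$ be a system which is not $m$-regular. We may assume that it is defined over a number field $K$, and we seek a reduction over $K$. If the linear members are dependent, we are done. Otherwise we restrict to their common kernel, so we may assume that all degrees are at least $2$. We first find a reduction over $\bar\bbQ$, and then descend $U$ and $\cN$ to $K$ in turn.

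\subsection{A reduction over the algebraic closure}

Suppose that $\cF$ has no reduction over $\bar\bbQ$ of ratio $L$, where $L$ is a large power of $m$. By Lemma~\ref{lem:weights}, after a change of basis the system $\cE=\cF^{[m]}$ is sufficiently strong and has integral coefficients. Let $p$ be a rational prime and put $P=p^D$. Summing \eqref{eq:upper} over values divisible by $p$, we find that $\cE$ has $\ll P^{mn-\#\cE+\epsilon}$ zeros over $\cO/p\cO$. If $p$ is large and splits completely in a field of definition for the components of $V(\cE)$, then by the Lang--Weil estimate it has $\gg P^{\dim V(\cE)}$ zeros. Thus $\cF$ is $m$-regular, a contradiction.

So there is a reduction $(U,\cN)$ over $\bar\bbQ$ of ratio $L=m^{O(1)}$. Put $\cG=\cF_{<d}$. We may assume that $\cG$ is sufficiently regular, since otherwise the inductive hypothesis completes the proof. Then the reduction has degree $d$, by \eqref{eq:budget}. We may also assume that $\cG$ is sufficiently strong and integral.

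\subsection{Descent of the space of forms}

Let $u=\dim U$. For a space $S$ of combinations of $\cF_d$ over $\bar\bbQ$, let $\varphi(S)$ be the mean of $\dim(S\cap U')$ over the conjugates $U'$ of $U$ over $K$. We have
\[
\varphi(S+S')+\varphi(S\cap S')\ge\varphi(S)+\varphi(S').
\]
So for each $\alpha>0$ there is a unique largest space $S_\alpha$ maximising $\varphi(S)-\alpha\dim S$, and it is defined over $K$. Call the maximum $\phi(\alpha)$. Then
\[
\phi(1)=0,\qquad \phi(2^{-m-1})\ge u/2,\qquad \phi(\alpha)-\phi(2\alpha)\le\alpha\dim S_\alpha .
\]
Hence there is $\alpha\le1/2$ such that $S=S_\alpha$ satisfies $\alpha\dim S\ge u/(2m+2)$.

For any $S'\subset S$ we have $\varphi(S)-\varphi(S')\ge\alpha\dim(S/S')$. So adding a suitable space $S\cap U'$ to $S'$ multiplies its codimension in $S$ by at most $1-\alpha$. It follows that $S$ lies in the sum of $\lceil m/\alpha\rceil$ conjugates of $U$. The corresponding conjugates of $\cN$ have at most $\lceil m/\alpha\rceil Lu\le m^{O(1)}\dim S$ members in all. After replacing $U$ by $S$ and increasing $L$, we may assume that $U$ is defined over $K$.

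\subsection{Descent of the new equations}\label{sec:descent}

Again write $u=\dim U$. Let $s$ be a large constant multiple of $L$, and put $b=\binom{s+d-1}{d}$. Let $\tilde U$ be the space spanned by the coefficients of $f(t_1x_1+\dots+t_sx_s)$ for $f\in U$. Put $\tilde\cG=\cG^{[s]}$ and $\tilde\cN=\cN^{[s]}$. Then
\[
\tilde U\subset(\tilde\cG,\tilde\cN),\qquad\dim\tilde U=bu,\qquad\#\tilde\cN\le t:=\lceil dLbu/s\rceil .
\]
Write $\cY=\cY_d(\tilde\cG)$. Polarising, we find that $\Gamma_f\in(\cY,\cY_d(\tilde\cN))$ for every $f\in\tilde U$.

Let $Z$ be the set of $K$-points of $V(\cY)$ at which all these $\Gamma_f$ vanish. We claim that its closure has codimension $\rho=O_d(t)$ in $V(\cY)$.

Fix an integral basis of $\tilde U$, and a number field $K'\supset K$ over which $\tilde\cN$ and the ideal memberships are defined. For large $H$ choose a prime $\mathfrak P$ of $K'$ of degree one, with norm $\asymp H^{d+1}$. Take $d$ random vectors of size $H$ in $\cO^{sn}$. Consider the values of the forms $\cY$ together with the values modulo $\mathfrak P$ of the forms $\cY_d(\tilde\cN)$, of which there are at most $2^dt$. By Lemma~\ref{lem:pos}, zero is a most likely value for this vector. So, with $\nu_d$ formed from $\tilde\cG$, the pigeonhole principle gives
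\[
\bbE\,\nu_d\,\one[\cY_d(\tilde\cN)\equiv0\bmod\mathfrak P]\gg H^{-(d+1)2^dt-\epsilon}.
\]
At the points counted here, each $\Gamma_f$ from our basis is an element of $\cO\cap\mathfrak P$ of norm $\ll H^{d+\epsilon}$. It is therefore zero, and the points lie in $Z$. Lemma~\ref{lem:SZ}, applied to the reduction of the closure of $Z$, now gives $\rho\le8d(d+1)2^dt$. This proves the claim.

The components of the closure of $Z$ are defined over $K$. Let $z\in Z$ be a general point on a component of largest dimension. By \eqref{eq:localeq}, near $z$ we have
\[
\Gamma_f\equiv\sum_{i\le2\rho}c_iu_i\pmod{\cY},
\]
where the $u_i$ vanish at $z$ and the regular functions $c_i$ depend linearly on $f\in\tilde U$. The conditions $c_i(z)=0$ define a subspace of codimension at most $2\rho$. Apply Lemma~\ref{lem:removal} over $K$, and restrict to the diagonal. We obtain a subspace $U'\subset\tilde U$ and a system $\cN'$ with degrees less than $d$, both over $K$, such that
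\[
U'\subset(\tilde\cG,\cN'),\qquad \dim U'\ge bu-O_d(t)\ge bu/2,\qquad \#\cN'\le m^{O(1)}u .
\]

Finally substitute $x_i=t_ix$ for a general $(t_1,\dots,t_s)\in K^s$. This maps $\tilde U$ to $U$ and $(\tilde\cG)$ into $(\cG)$. Any $b$ general substitutions are jointly injective on $\tilde U$, so the image of $U'$ under one of them has dimension at least $u/2$. This is a reduction of $\cF$ over $K$ of ratio $m^{O(1)}$. Proposition~\ref{prop:red} follows, and the induction on $d$ is complete. \qed

\section{The circle method}\label{sec:circle}

Let $\cF$ be sufficiently strong with coefficients in $\cO$. A \emph{weight of complexity $B\geq 1$} is a pair $W=(W_\infty,W_f)$ of the following kind. The function $W_\infty$ is smooth and supported in a fixed ball in $(K\otimes\bbR)^n$, and its derivatives of order at most $nD+1$ are bounded by $B$. The function $W_f$ on $\cO^n$ is bounded by $1$ and periodic modulo some positive integer at most $B$. Put
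\[
N_\cF(W,P)=P^{\cD(\cF)-n}\sum_{x\in\cO^n\cap V(\cF)}W_\infty(P^{-1/D}x)W_f(x).
\]
In this section the positive constants $C$ and $\delta$ may depend on $K$ and $\cF$, and may change from line to line.

\begin{proposition}\label{prop:circle}
There is a linear functional $\mu_\cF$ such that
\[
N_\cF(W,P)=\mu_\cF(W)+O(B^CP^{-\delta}).
\]
Suppose that $\cF$ has a nonsingular zero over every completion of $K$. Then $\mu_\cF$ is an absolutely convergent product of nonnegative measures on $(K\otimes\bbR)^n$ and on the spaces $(\cO\otimes\bbZ_p)^n$. On the nonsingular locus each factor is the usual Leray measure.
\end{proposition}

We use induction on $d$. For the empty system $N_\cF$ is a Riemann sum. In general, keep the notation of \S\ref{sec:equi} with $f_G=G$, and put
\[
S(\chi)=P^{\cD(\cG)-n}\sum_{x\in\cO^n\cap V(\cG)}W_\infty(P^{-1/D}x)W_f(x)\,\chi(\bF(x)).
\]
Then $N_\cF(W,P)=P^{dR}\int S(\chi)\,d\chi$. Identify the group of characters with $\bbR^{DR}/\bbZ^{DR}$. Let $\mathfrak M(Z)$ be the set of $\chi=a+P^{-d/D}\gamma$, where $a$ has finite order at most $Z$ and $\|\gamma\|\le Z$.

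\subsection{The minor arcs}

Write $\one[G=0]$ as $\one[M_G\mid G]$ times an average of characters of $G$, and expand $W$ in characters. By \eqref{eq:modsize}, for every $T>0$ we get
\begin{equation}\label{eq:compare}
S(\chi)\ll B^CP^{2d\sigma T}S_T(\chi).
\end{equation}

\begin{lemma}\label{lem:minor}
For each $\Delta>0$ there is $\delta>0$ such that
\[
P^{dR}\int_{\chi\notin\mathfrak M(P^\Delta)}|S(\chi)|\,d\chi\ll B^CP^{-\delta}.
\]
\end{lemma}

\begin{proof}
We begin with a pointwise bound. Choose $\theta>0$ small in terms of $\Delta$, $K$ and $\cF$, and then $T>0$ small in terms of $\theta$. Put $Q=P^{1-\theta}$, and form the group $\cX_T$ at the scale $Q$. Its elements are $\gg Q^{-d/D}$ apart. So by \eqref{eq:XT}, its neighbourhood of radius $Q^{-d/D}$ has measure $\gg Q^{-2d\sigma T}$. By the pigeonhole principle there is a positive integer $q\ll Q^{2d\sigma T}$ with
\[
q\chi=\chi_1+\chi_2,\qquad\chi_1\in\cX_T,\qquad\|\chi_2\|\ll Q^{-d/D}.
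\]
We have $|q|\le P^\theta$. If $\chi\notin\mathfrak M(P^\Delta)$ and $P$ is large, then $\chi_1\ne0$.

Use \eqref{eq:shrink} to lower the size of each vector in $\beta_P(\chi)$ from $P$ to $Q/2$, with the multiplier $q$ for the first vector and $1$ for the others. There is no loss when $j=0$. The terms with $j\ge1$ contribute at most $P^{C\theta}$ times what they would contribute if all sizes were $P$. By \eqref{eq:moments} and \eqref{eq:mink} this is $\ll P^{C\theta-1}$. Next, the function $\chi_2(\bGamma)\prod_i g_{Q/2}(x_i)/g_Q(x_i)$ is a combination of characters of $(x_1,\dots,x_d)$ with bounded total mass. So Lemmas~\ref{lem:pos} and~\ref{lem:decay} give
\[
\beta_P(\chi)\ll\beta_{Q/2}(q\chi)+P^{-1/2}\ll\beta_Q(\chi_1)+P^{-1/2}\ll P^{-\kappa_1T/2}.
\]
Lemma~\ref{lem:weyl} with $\chi'=0$, together with \eqref{eq:compare}, now shows that
\[
S(\chi)\ll B^CP^{-\kappa_2T}\qquad(\chi\notin\mathfrak M(P^\Delta)).
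\]

We return to the scale $P$. For any fixed $T'$, by \eqref{eq:repel} and \eqref{eq:compare}, the set on which $|S(\chi)|>B^CP^{-\kappa_2T'/2}$ meets each coset of $\cX_{T'}$ at most once when $P$ is large. Its measure is therefore $\ll P^{-dR+2d\sigma T'}$. Summing over $T'=T,2T,4T,\dots$ as in \S\ref{sec:equiproof} gives the lemma with $\delta=\kappa_2T/4$.
\end{proof}

\subsection{The major arcs}

\begin{proof}[Proof of Proposition~\ref{prop:circle}]
Let $W_{a,\gamma}$ be the weight obtained by multiplying $W_f$ by $\ee(a\cdot\bF)$ and $W_\infty$ by $\ee(\gamma\cdot\bF)$. Call the larger of $\|\gamma\|$ and the order of $a$ the \emph{height} of $(a,\gamma)$. We integrate over pairs $(a,\gamma)$ using counting measure in $a$ and Lebesgue measure in $\gamma$. The pairs of height at most $Z$ have measure $\ll Z^C$. By induction, for such pairs
\[
S(a+P^{-d/D}\gamma)=N_\cG(W_{a,\gamma},P)=\mu_\cG(W_{a,\gamma})+O((BZ)^CP^{-\delta}).
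\]
Take $Z=P^\Delta$ with $\Delta$ small. Distinct pairs of height at most $2Z$ then give distinct characters. So Lemma~\ref{lem:minor} yields both
\[
N_\cF(W,P)=\int_{\text{height}\le Z}\mu_\cG(W_{a,\gamma})+O(B^CP^{-\delta})
\]
and
\[
\int_{Z<\text{height}\le2Z}|\mu_\cG(W_{a,\gamma})|\ll B^CZ^{-\delta}.
\]
The second estimate does not involve $P$, and so it holds for all large $Z$. Thus $\mu_\cF(W)=\int\mu_\cG(W_{a,\gamma})$ converges absolutely, and the asymptotic formula follows.

Now suppose that $\cF$ has nonsingular zeros everywhere locally. Then so does $\cG$. By induction $\mu_\cG=\prod_{p\le\infty}\mu_{\cG,p}$, and no factor is zero. For a product weight $W=\prod W_p$, the integrand $\mu_\cG(W_{a,\gamma})$ is the product of the Fourier transforms $J_p$ of the measures $\bF_*(W_p\,\mu_{\cG,p})$. Absolute convergence for all $W$ shows that each $J_p$ is integrable and that $\sum_{p<\infty}\sum_{\alpha\ne0}|J_p(\alpha)|$ is finite. Hence $\mu_\cF(W)=\prod_p\int J_p$, with absolute convergence.

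By Fourier inversion, $\int J_p$ is the value at $0$ of the continuous density of $\bF_*(W_p\,\mu_{\cG,p})$. This defines a nonnegative measure $\mu_{\cF,p}$. Near a nonsingular zero of $\cF$ it is the Leray measure, by the implicit function theorem.
\end{proof}

\section{The proof of Theorems~\ref{thm:main}, \ref{thm:cyc} and \ref{thm:HL}}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:HL}]
Take the parameter of \S\ref{sec:notation} to be a large multiple of $\log 3R$. If $C_0$ is large enough, then \eqref{eq:budget} and Lemma~\ref{lem:weights}(i) show that $\cF$ is sufficiently strong after a change of basis. Clear denominators and apply Proposition~\ref{prop:circle}. Under the stated local conditions every factor of $\mu_\cF$ gives the weight positive mass.
\end{proof}

We need one local result. Its proof compares a lower bound, coming from a count of equations, with an upper bound which we deduce from \eqref{eq:upper}.

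\begin{lemma}\label{lem:local}
Let $\cF$ be a sufficiently strong system over $K$, and let $v$ be a finite place. Then $\cF$ has a nonsingular zero over a finite unramified extension of $K_v$.
\end{lemma}

\begin{proof}
Let $R=\#\cF$, and assume that $\cF$ is integral. Let $\cT$ be the derived system of $2R$ forms $F(x)$ and $\nabla F(x)\cdot y$. Apply \eqref{eq:upper} to $\cT$ over $K(\sqrt{-1})$, of degree $D$ say, with $P=\eta^{-D}$. Every point of the unit ball lies within $O(\eta)$ of $\eta$ times a lattice point. So the set where $\|\cT\|\le\eta$ in the unit ball has volume $\ll\eta^{2RD-\epsilon}$.

Up to constants this volume is a product over the $D/2$ complex places. Each factor is $\gg\eta^{4R}$, because $\cT$ has nonsingular zeros by Proposition~\ref{prop:red} and \eqref{eq:corank}. So each factor is $\ll\eta^{4R-\epsilon}$. By homogeneity, $\|\cT\|^{-2s}$ is locally integrable on $\bbC^{2n}$ for every $s<2R$.

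Take a log resolution $h\colon Y\to\bbA^{2n}$ of the ideal $(\cT)$ over $K$. Cover $Y$ by finitely many affine charts with \'etale coordinates $y_i$, in which $(\cT)$ pulls back to $(\prod y_i^{a_i})$ and the Jacobian of $h$ is a unit times $\prod y_i^{k_i}$. Here we take $a_i=k_i=0$ if $y_i$ is a unit. Fix $s=2R-\frac14$. The integrability just proved gives $k_i-sa_i>-1$ for all $i$.

Let $E/K_v$ be finite and unramified, with maximal ideal $\mathfrak p$ and residue field of order $Q$. Normalise the absolute value so that a uniformiser has size $Q^{-1}$, and let $\|\cT\|$ be the maximum norm. Since $h$ is proper, the preimage of the unit polydisc over $\bar K_v$ is a finite union of sets, each bounded in one of the charts; see \cite[\S6.1]{Serre}. As $E/K_v$ is unramified, a fixed regular function is at most $Q^C$ at the $E$-points of such a set, where $C$ is independent of $E$. The coordinate maps have fibres of bounded size. So changing variables gives
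\begin{equation}\label{eq:padic}
\int_{\cO_E^{2n}}\|\cT\|^{-s}\ll Q^C,
\end{equation}
with $C$ and the implied constant independent of $E$.

Suppose that the lemma is false, and fix an integer $k>4C$. By Greenberg \cite{Greenberg}, the zeros of $\cF$ modulo $\mathfrak p^k$ are the points over the residue field of a subscheme of $\bbA^{nk}$. This scheme is defined by $Rk$ equations and does not depend on $E$. It contains the origin, so it has a component of dimension at least $(n-R)k$. By the Lang--Weil estimate there are arbitrarily large $Q$ for which the zeros modulo $\mathfrak p^k$ have measure $\gg_kQ^{-Rk}$ in $\cO_E^n$.

By Hensel's lemma and our supposition, every maximal minor of the Jacobian at such a point $x$ has valuation at least $k/2$. So the $y$ with $\nabla F(x)\cdot y\equiv0\bmod\mathfrak p^k$ for all $F$ have measure at least $Q^{-Rk+k/2}$. The integral in \eqref{eq:padic} is therefore $\gg_kQ^{sk-2Rk+k/2}=Q^{k/4}$. This is a contradiction.
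\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m=\lceil(\log3R)^{C_0}\rceil$, with $C_0$ large. Starting from $F_1,\dots,F_R$, perform the reductions given by Proposition~\ref{prop:red} for as long as possible. For a suitable $M=m^{O(1)}$, each of them lowers $\#\cF^{[M]}$. So the process stops, and the number of forms never exceeds $RM^d\le R(\log3R)^C$. We reach an $m$-regular system $\cF$ over $K$ whose ideal contains the $F_i$. Let $X$ be the projective variety which it defines.

By \eqref{eq:corank}, the affine cone over $X$ is a complete intersection which is nonsingular in codimension one. It is therefore normal. It is also geometrically connected, and so it is geometrically integral. After restricting to the kernel of the linear members, we may assume that all degrees are at least $2$.

Regularity is unaffected by extension of the field. Given smooth local points, lift them to the cone, integrally at the finite places. Theorem~\ref{thm:HL}, with a suitable residue class and with $W$ supported near the archimedean point, gives (i). As in the proof of that theorem we may take $\cF$ to be sufficiently strong, and then Lemma~\ref{lem:local} gives (ii).
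\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cyc}]
Let $X$ be as in Theorem~\ref{thm:main}. It is geometrically integral. So by the Lang--Weil estimate and Hensel's lemma, it has a smooth $K_v$-point for all but finitely many $v$. At each remaining finite place it has a smooth point over an unramified extension, and such an extension is generated by a root of unity. Let $\zeta$ be a root of unity whose order is divisible by $4$ and by the orders of these generators. Then $X$ has a smooth point over every completion of $K(\zeta)$. By Theorem~\ref{thm:main}(i) it has a point over $K(\zeta)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:linear}]
Among $n\times2s$ matrices, those of rank less than $s$ form a cone of codimension $(s+1)(n-s+1)$. A general rational subspace of this dimension meets the cone only at the origin. Restrict $\cF^{[2s]}$ to such a subspace, where $\cF$ is the given system. This gives at most $R(2s)^d$ forms in at least $sn/2$ variables. By Theorem~\ref{thm:cyc} they have a nontrivial zero over $\bbQ^{\mathrm{ab}}$. Its columns span a subspace of $V(\cF)$ of dimension at least $s$.
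\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:smooth}]
Let $\cF$ be the defining system, and let $m$ be as in the proof of Theorem~\ref{thm:main}. Suppose that $\cF$ has a reduction of ratio $L=m^{O(1)}$. Then some nonzero combination of one of the lists $\cF_e$ is congruent modulo $(\cF_{<e})$ to $\sum_{i\le LR}u_iv_i$, for forms $u_i,v_i$ of positive degree. If $n>(2L+1)R$, then $\cF$ and the $u_i,v_i$ have a nontrivial common zero over $\bar\bbQ$, and the Jacobian of $\cF$ does not have full rank there. This contradicts smoothness. So $\cF$ is $m$-regular by Proposition~\ref{prop:red}, and in Theorem~\ref{thm:main} we may take $X$ to be the given variety.
\end{proof}

\end{document}
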